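\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\db{\bar\partial}
\newcommand\ddb{i\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[]{Non-K\"ahler solutions to the Strominger system with a large radius limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact non-K\"ahler solutions to the Strominger system that have a large radius limit. Along our families $\alpha'$ is positive and tends to zero, while the curvature and its derivatives stay bounded and the injectivity radius stays bounded below. Thus every length scale becomes arbitrarily large in string units, a behaviour that was expected only on K\"ahler manifolds. The connection in the anomaly cancellation equation can be either the Chern connection or an instanton, and in the second case the heterotic equations of motion hold. The solutions come from a gluing theorem: two asymptotically cylindrical Calabi--Yau threefolds whose K\"ahler classes do not match are joined by a neck, of length comparable to $1/\alpha'$, that carries flux. The theorem applies to simply connected threefolds of infinitely many homotopy types, none of which is the homotopy type of a compact K\"ahler manifold.
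\end{abstract}

\section{Introduction}

\noindent
Our aim is to show that a non-K\"ahler compactification of the heterotic string can be large, in every direction, compared with the string length $\sqrt{\alpha'}$. Let $X$ be a compact complex threefold with a holomorphic volume form $\Psi$ and a holomorphic vector bundle $V$. The system of Strominger \cite{Str} and Hull \cite{Hull} asks for a Hermitian form $\omega$ on $X$ and a Hermitian metric on $V$, with Chern curvature $F$, such that
\begin{gather}
d\big(\|\Psi\|_\omega\,\omega^2\big)=0,\qquad F\wedge\omega^2=0,\label{susy}\\
\ddb\omega=\frac{\alpha'}{4}\big(\tr R\wedge R-\tr F\wedge F\big).\label{anomaly}
\end{gather}
The traces are complex, so that $[\tr F\wedge F]=-8\pi^2\ch_2(V)$, and the physical sign is $\alpha'>0$. In the anomaly cancellation equation \eqref{anomaly}, $R$ is the curvature of a metric connection $\nabla$ on the tangent bundle. We treat the two usual choices:
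\begin{enumerate}
\item[(C)] $\nabla$ is the Chern connection of $\omega$, as in \cite{LY,FuYau};
\item[(I)] $\nabla$ is a Hermitian instanton, i.e. $R^{0,2}=0$ and $R\wedge\omega^2=0$.
\end{enumerate}
By a theorem of Ivanov \cite{Iv}, solutions of type (I) satisfy the heterotic equations of motion.

On K\"ahler threefolds, solutions with small $\alpha'$ are obtained by perturbing the Ricci-flat metric \cite{LY,AG,CPY}. The first non-K\"ahler solutions were found by Fu and Yau \cite{FuYau} on torus bundles over K3 surfaces; see also \cite{GF,FGV}. Fei, Huang and Picard \cite{FHP} found infinitely many topological types among fibrations over curves of genus at least three. Invariant solutions on quotients of Lie groups appear in \cite{FIUV,FeiYau}. Otal, Ugarte and Villacampa \cite{OUV} solved the equations of motion on three such spaces, and Otal and Ugarte \cite{OU} proved that there are no others for invariant solutions with non-flat $\nabla$ in the family $\nabla^{\varepsilon,\rho}$ of \cite{OUV}.

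The system is the beginning of an expansion in $\alpha'$, so it is a reliable approximation to string theory only when all lengths are much larger than $\sqrt{\alpha'}$. We say that a family of solutions has a \emph{large radius limit} if $\alpha'\to0$ and there are constants $c,C_k>0$ such that
\begin{equation}\label{large}
\operatorname{inj}(\omega)\geq c,\qquad |D^k\mathrm{Rm}|+|D^kd\omega|+|D^kR|+|D^kF|\leq C_k\quad(k\geq0).
\end{equation}
Here $\mathrm{Rm}$ is the Riemann tensor and $D$ denotes covariant differentiation. The system is invariant under $(\omega,\alpha')\mapsto(\lambda\omega,\lambda\alpha')$. Hence, in units where $\alpha'=1$, the injectivity radius of such a family tends to infinity and all curvatures tend to zero.

Non-K\"ahler solutions have been widely expected to have no such limit. If solutions converge smoothly on a compact manifold as $\alpha'\to0$, the limit is pluriclosed and conformally balanced, and therefore K\"ahler \cite{IP}. Moreover, on torus bundles the integral of \eqref{anomaly} ties the size of the fibres to $\alpha'$. The usual conclusion is that a topologically non-K\"ahler vacuum has cycles of string size; see \cite[Appendix~A]{AL}, the introductions of \cite{MMS,IsPr}, and the discussion in \cite{MP}. We know of no earlier non-K\"ahler family for which \eqref{large} has been established.

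We prove that this expectation is false for the Strominger system. For every odd $m\geq1$ we construct a family $X_{m,T}$ of complex structures with trivial canonical bundle on a closed simply connected $6$-manifold. \emph{For all large $T$, and for both choices {\rm(C)} and {\rm(I)}, the system has a smooth solution on $X_{m,T}$ with $\alpha'=1/(2\pi T)$, and these solutions satisfy \eqref{large}} (Theorem~\ref{main}). The manifolds are not homotopy equivalent to compact K\"ahler manifolds, and they realize infinitely many homotopy types. The Bismut connection of the solutions has holonomy $\mathrm{SU}(3)$.

The argument of \cite{IP} is avoided because the diameter grows like $1/\alpha'$. We join two asymptotically cylindrical Calabi--Yau threefolds along a neck $S\times S^1\times[0,T]$, where $S$ is a K3 surface. The two pieces induce different K\"ahler classes on $S$, and for this reason the result need not be K\"ahler. Along the neck we let the class move linearly from one value to the other. The motion is a flux of size $1/T$, and the anomaly of each piece supplies exactly the source for it. A cohomological matching condition expresses this balance, and our gluing theorem (Theorem~\ref{gluing}) shows that it suffices for existence.

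Several ingredients are taken from earlier work. The long neck is modelled on Kovalev's connected sums \cite{Kov}, and the two pieces are the blocks of Kovalev and Lee \cite{KL}, with the metrics of \cite{TY,HHN} and the instantons of \cite{SE,JW}. Hashimoto and Sano \cite{HS} obtained non-K\"ahler threefolds by gluing with an automorphism of infinite order, and Lee \cite{Lee} used two involutions in this way in dimension four. Varying the metric by Aeppli-exact forms and Bott--Chern forms follows \cite{GRST}.

Section~\ref{sec2} introduces the threefolds, the matching condition and a model metric. In Section~\ref{sec3} we solve the anomaly cancellation equation for fixed curvature forms, and in Section~\ref{sec4} we construct the instantons, with estimates independent of $T$. The gluing theorem is proved in Section~\ref{sec5} and applied in Section~\ref{sec6}. Section~\ref{sec7} treats holonomy and topology.

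\section{A family of threefolds and a model metric}\label{sec2}

\noindent
Let $S$ be a K3 surface with holomorphic $2$-form $\Psi_S$. Let $\sigma_0,\sigma_1$ be holomorphic involutions of $S$, both with fixed points, such that $\sigma_j^*\Psi_S=-\Psi_S$. For $j=0,1$, the quotient of $S\times\PP^1$ by $(x,z)\mapsto(\sigma_jx,9/z)$ has curves of $A_1$ singularities over $z=\pm3$. Blowing them up gives a smooth projective threefold $Y_j$, fibred over $\PP^1$ with two singular fibres. We use the following standard facts (see \cite{KL}).
\begin{itemize}
\item The region $|z|<3$ of $Y_j$ is a product $S\times\{|z|<3\}$. Let $i_j\colon S\to Y_j$ be the fibre $z=0$. The form $\Psi_S\wedge dz/z$ extends to $Y_j$ with a simple pole along $S$ and no zeros.
\item The complement $Z_j=Y_j\setminus S$ is simply connected.
\item One has $h^{2,0}(Y_j)=0$, and $N_j=i_j^*H^2(Y_j,\R)\subset H^{1,1}(S,\R)$ is the $\sigma_j$-invariant part of $H^2(S,\R)$.
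\item The involution $\iota(x,z)=(x,-z)$ acts on $Y_j$ and exchanges the singular fibres. Every K\"ahler class in $N_j$ is the restriction of an $\iota$-invariant K\"ahler class of $Y_j$.
\end{itemize}

Write $z_j$ for the coordinate $z$ on $Y_j$, chosen with $|z_j|\leq3$, and put $t_j=-\log|z_j|$. For large $T$, we define $X_T$ by gluing the open sets $|z_j|>e^{-T}/3$ of $Y_0$ and $Y_1$ through
$$z_0z_1=e^{-T},$$
using the identity on $S$. This is a compact complex threefold, on which $\iota$ acts, and
$$\Psi=\Psi_S\wedge dz_0/z_0=-\Psi_S\wedge dz_1/z_1$$
is a holomorphic volume form. Write $z_0=e^{-t-i\theta}$, so that $t_0=t$ and $t_1=T-t$. We call $\{0\leq t\leq T\}$ the \emph{neck} and $\{t_j\leq0\}$ the \emph{caps}. Let $\rho=\min(t_0,t_1)$ on the neck and $\rho=0$ on the caps.

\begin{definition}\label{data}
\emph{Matching data} consist of K\"ahler classes $\kappa_j\in N_j$ and a bundle $V=\bigoplus_aV_a$ on $X_T$, each summand being of one of two types:
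\begin{enumerate}
\item[(a)] $V_a$ is glued from $\iota$-equivariant holomorphic $\mathrm{SL}(r,\C)$-bundles on $Y_0$ and $Y_1$. On $|z_j|<3$ both are equivariantly identified with the pull-back of one $\mathrm{SL}(r,\C)$-bundle $W$ on $S$, which is slope stable for $\kappa_0$ and for $\kappa_1$.
\item[(b)] $V_a=\mathcal O(\Delta)$, where $\Delta$ is a divisor supported on the singular fibres and $\iota^*\Delta=-\Delta$.
\end{enumerate}
The data are independent of $T$. If $V^j$ denotes the corresponding bundle on $Y_j$, we require
\begin{equation}\label{match}
c_2(Y_j)+\ch_2(V^j)=(i_j)_*(\kappa_{1-j}-\kappa_j)\quad\text{in }H^4(Y_j,\R),\qquad j=0,1.
\end{equation}
\end{definition}

We fix matching data until Section~\ref{sec6}. The letters $C$ and $\delta$ denote positive constants independent of $T$, which may change from line to line. The notation $O(\cdot)$ refers to all derivatives, and $T$ is always assumed large.

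For $s\in[0,1]$, let $k_s$ be the Ricci-flat K\"ahler form on $S$ in the class $\kappa_s=(1-s)\kappa_0+s\kappa_1$. Let $\mu$ be the multiple of $\Psi_S\wedge\bar\Psi_S$ of total mass one. Then
$$k_s^2=v(s)\,\mu,\qquad k_s=(1-s)k_0+sk_1+\ddb\varphi_s,$$
where $v(s)=\kappa_s^2$ and $\varphi_s$ is smooth in $s$ with $\varphi_0=\varphi_1=0$. Write $\Theta(\omega)=\|\Psi\|_\omega\omega^2$, and normalize the norm so that $\|\Psi\|^2_\omega\omega^3=3\mu\wedge dt\wedge d\theta$ on the neck. The cylindrical metrics
$$c_s=k_s+v(s)\,dt\wedge d\theta$$
satisfy
$$\|\Psi\|_{c_s}=1/v(s),\qquad \Theta(c_s)=\mu+2k_s\wedge dt\wedge d\theta .$$
The last form remains closed when $s$ is a function of $t$. This is the reason for our choice of the coefficient of $dt\wedge d\theta$.

By \cite[Theorem D]{HHN}, $Z_j$ carries a Ricci-flat K\"ahler form $\omega_j$ with $\|\Psi\|_{\omega_j}=1/v(j)$ and $\omega_j-c_j=O(e^{-\delta t_j})$. We take it in an $\iota$-invariant class, so it is $\iota$-invariant by the uniqueness theorem \cite[Theorem E]{HHN}. Its holonomy is $\mathrm{SU}(3)$. Indeed, otherwise the simply connected manifold $Z_j$ would split off a flat factor, contradicting linear volume growth. Integrating from $t_j=\infty$, we write on the end
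$$\omega_j-c_j=d\gamma_j,\qquad \Theta(\omega_j)-\Theta(c_j)=d\Gamma_j,$$
with $\gamma_j,\Gamma_j=O(e^{-\delta t_j})$ invariant under $\iota$.

Fix smooth functions $\psi,\tau\colon\R\to\R$ which vanish on $(-\infty,0]$, map $[0,1]$ to itself, and satisfy $\psi(t)=1$ and $\tau(t)=t$ for $t\geq1$. Put $\chi_j=1-\psi(t_j-T/2)$. Define $s\colon X_T\to[0,1]$ by $s=\tau(t_0)/T$ for $t\leq T/2$ and $s=1-\tau(t_1)/T$ for $t\geq T/2$. On the neck we set
\begin{align*}
\omega_T&=(1-s)k_0+sk_1+\ddb\varphi_s+v(s)\,dt\wedge d\theta+\textstyle\sum_j\big(d(\chi_j\gamma_j)\big)^{1,1},\\
\zeta&=k_s/v(s)+dt\wedge d\theta+\textstyle\sum_jd(\chi_j\gamma_j)/v(j),\\
\Theta_*&=\mu+2k_s\wedge dt\wedge d\theta+\textstyle\sum_jd(\chi_j\Gamma_j).
\end{align*}
Here $\ddb$ is the operator of $X_T$. These forms extend smoothly over the caps as $\omega_j$, $\omega_j/v(j)$ and $\Theta(\omega_j)$.

All our glued objects have the same shape. On the half neck $0\leq t_j\leq T/2$, a collection of tensors $\mathbf m$ is given by
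$$\mathbf m=\mathbf n+(\mathbf m_j-\mathbf n_j)+O(e^{-\delta T}).$$
Here $\mathbf m_j$ lives on $Z_j$ and converges exponentially to a translation invariant $\mathbf n_j$. The term $\mathbf n$ varies slowly: its jets at a point differ by $O(1/T)$ from those of a translation invariant $\mathbf n_s$, which depends smoothly on $s$. In particular $\mathbf n-\mathbf n_j=O((1+\rho)/T)$. Glued metrics of this shape are uniformly positive, because at each point one of $\mathbf n-\mathbf n_j$ and $\mathbf m_j-\mathbf n_j$ is small. If $\Phi$ is a smooth function of finitely many derivatives of the tensors, the mean value theorem for mixed second differences gives
\begin{equation}\label{patch}
\Phi(\mathbf m)=\Phi(\mathbf n)+\Phi(\mathbf m_j)-\Phi(\mathbf n_j)+O(T^{-1}e^{-\delta\rho}).
\end{equation}
Thus $\Phi(\mathbf m)=O(1/T)$ if $\Phi$ vanishes on the $\mathbf m_j$ and on every $\mathbf n_s$.

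\begin{proposition}\label{model}
The forms $\omega_T$ are $\iota$-invariant Hermitian metrics of volume at most $CT$. They are uniformly bounded in every $C^k$, and uniformly positive, in holomorphic charts of a fixed size. Put $\Theta_T=\Theta(\omega_T)$. Then:
\begin{enumerate}
\item[{\rm(i)}] $d\Theta_*=0$ and $\Theta_T-\Theta_*=O(1/T)$;
\item[{\rm(ii)}] $d\zeta=ds\wedge\partial_s(k_s/v(s))$ and $\|\Psi\|_{\omega_T}\omega_T-\zeta=O(1/T)$;
\item[{\rm(iii)}] $T\,\ddb s=b_0-b_1$, where $b_j=\frac12\tau''(t_j)\,dt\wedge d\theta$ is supported in $0\leq t_j\leq1$ and has integral $\pi$, and
$$T\,\ddb\omega_T=\textstyle\sum_jb_j\wedge(k_{1-j}-k_j).$$
\end{enumerate}
\end{proposition}

\begin{proof}
The estimates follow from \eqref{patch}. The identities follow from the definitions, since $\ddb f(t)=\frac12f''dt\wedge d\theta$ and the $(1,1)$-part of a closed form is $\partial\db$-closed.
\end{proof}

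From now on, norms on $X_T$ are taken with respect to $\omega_T$.

\section{The anomaly cancellation equation}\label{sec3}

\noindent
We set
$$\alpha'=\frac{1}{2\pi T}.$$
The tangent bundle of $X_T$ is glued from the logarithmic tangent bundles $T_{Y_j}(-\log S)$, which are pulled back from $TS\oplus\mathcal O$ near $S$. On these bundles, and on the summands of $V^j$, choose metrics $\hat h$ independent of $T$. We require that on $t_j\geq0$ they are pulled back from metrics on $S$, the same for both values of $j$. For summands of type (b) we take $\hat h$ constant there, with curvature odd under $\iota$. These metrics glue, and they define a form
$$\hat P=\tr\hat R\wedge\hat R-\tr\hat F\wedge\hat F$$
on each $Y_j$ and on $X_T$.

Since $X_T$ need not be K\"ahler, we solve the $\partial\db$-equation on the two blocks and match the solutions. Let $\mathcal H$ be the space of real harmonic $(1,1)$-forms on $(S,k_0)$. A harmonic function $g(z)$ with values in $\mathcal H$ defines a $\partial\db$-closed $(1,1)$-form. Let $\mathcal E_j$ be the space of smooth exact real $(2,2)$-forms on $Y_j$ that vanish for $t_j\geq1$.

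\begin{lemma}\label{block}
There are constants $C$ and $l$ with the following property. Every $e\in\mathcal E_j$ equals $\ddb\eta$ for a smooth real form $\eta$ on $Y_j$ which is a harmonic $\mathcal H$-valued function on $|z_j|<e^{-2}$ and satisfies $\sup|\eta|\leq C\|e\|_{C^l}$.

Moreover, every $a\in\mathcal H$ with $[a]\in N_j$ extends from this region to a $\partial\db$-closed real $(1,1)$-form $\hat a$ on $Y_j$.
\end{lemma}

\begin{proof}
By the $\partial\db$-lemma on $Y_j$ we have $e=\ddb\beta$. On $S\times\mathbb D$, where $\mathbb D$ is the disc $t_j>1$, the form $\partial\beta$ is $\db$-closed. The K\"unneth formula gives
$$H^1(S\times\mathbb D,\Omega^2)=H^{1,1}(S)\otimes\mathcal O(\mathbb D)\,dz.$$
Hence $\partial\beta=\partial g+\db B$, with $g\colon\mathbb D\to\mathcal H$ harmonic and $B$ of type $(2,0)$. The form $\partial B$ is holomorphic. After subtracting from $B$ a form $f(z)\Psi_S$ with $f$ holomorphic, we may assume $\partial B=0$.

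Then $\beta-g-B-\bar B$ is closed, so it is the sum of a harmonic form on $S$ and an exact form $d\gamma$. Taking $(1,1)$-parts and changing $g$ by a constant, we get $\beta=g+(d\gamma)^{1,1}$. Now put
$$\eta=\beta-\big(d(\psi(t_j-1)\gamma)\big)^{1,1},$$
with $\gamma$ multiplied by a cut-off supported in $t_j>1$, as we may arrange by the choice of $\psi$. Thus $\ddb$ maps the Fr\'echet space of forms $\eta$ of the required kind onto the Fr\'echet space $\mathcal E_j$. The estimate follows from the open mapping theorem.

For the last claim, take a closed $(1,1)$-form on $Y_j$ whose class restricts to $[a]$. On $S\times\mathbb D$ it equals $a+d\gamma$, and we correct it in the same way.
\end{proof}

\begin{proposition}\label{bianchi}
There is a continuous real $(1,1)$-form $\eta$ on $X_T$ such that $\sup|\eta|\leq C$ and, in the sense of currents,
$$\ddb\big(\omega_T+T^{-1}\eta\big)=\frac{\alpha'}{4}\hat P .$$
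\end{proposition}

\begin{proof}
Since $[S]^2=0$ on $Y_j$, we have $\ch_2(T_{Y_j}(-\log S))=-c_2(Y_j)$. By \eqref{match}, the class of $\hat P$ on $Y_j$ is therefore $8\pi^2(i_j)_*(\kappa_{1-j}-\kappa_j)$. In particular $\int_S\hat P=0$, so on the neck $\hat P=\ddb\eta_S$ for a real $(1,1)$-form $\eta_S$ on $S$.

If $a$ is a closed form on $S$, then $b_j\wedge a$ represents $\pi(i_j)_*[a]$. Hence the forms
$$e_j=\frac1{8\pi}\Big(\hat P-\ddb\big(\psi(t_j)\eta_S\big)\Big)-b_j\wedge(k_{1-j}-k_j)$$
belong to $\mathcal E_j$. They do not depend on $T$, and we extend them by zero to $X_T$. By Proposition~\ref{model}(iii), it suffices to solve $\ddb\eta=e_0+e_1$ with $\eta$ uniformly bounded.

Let $e\in\mathcal E_0$, and take $\eta$ from Lemma~\ref{block}. For $t_0>2$ write $\eta=c+g(z_0)$, with $c\in\mathcal H$ and $g(0)=0$. The space $N_0+N_1$ contains a K\"ahler class, so it is non-degenerate by the Hodge index theorem. We can therefore decompose $c=a_0+a_1+a^\perp$, linearly in $c$, with $[a_j]\in N_j$ and $[a^\perp]$ orthogonal to $N_0+N_1$. Define
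$$
\tilde\eta=\begin{cases}\eta-\hat a_0-s\,a^\perp&\text{where }t_1>2,\\
\hat a_1+(1-s)\,a^\perp+\psi(t_1)\,g&\text{where }t_0>2.\end{cases}
$$
The two expressions agree on the overlap, and $\sup|\tilde\eta|\leq C\|e\|_{C^l}$. Furthermore
$$\ddb\tilde\eta=e-T^{-1}(b_0-b_1)\wedge a^\perp+e',$$
where $e'$ is the part of $\ddb(\psi(t_1)g)$ supported in $0\leq t_1\leq1$.

We have $b_j\wedge a^\perp\in\mathcal E_j$, because $(i_j)_*[a^\perp]=0$. The form $e'$ is an $\mathcal H$-valued $2$-form in the variable $z_1$. Its integral vanishes, since the harmonic function $g$ has zero flux through circles. Hence $e'\in\mathcal E_1$. Also $\|e'\|_{C^l}\leq Ce^{-T}\|e\|_{C^l}$, because $g(0)=0$.

Thus we have solved the equation up to an error in $\mathcal E_0\oplus\mathcal E_1$ of norm at most $CT^{-1}\|e\|_{C^l}$. The same holds for $e\in\mathcal E_1$. Iterating gives a uniformly convergent series, whose sum is the required solution.
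\end{proof}

\section{The instantons}\label{sec4}

\noindent
For forms on $X_T$ we use the norm
$$\|\cdot\|=\|\cdot\|_{L^2}+\|\cdot\|_{C^{2,1/2}}.$$
Given $A>0$, let $\mathcal K_A$ be the set of $\iota$-invariant \emph{closed} real $(2,2)$-forms $\Theta$ with $\|\Theta-\Theta_T\|\leq AT^{-1/2}$. We write $C_A$ for constants that may depend on $A$ but not on $T$, and we take $T$ large in terms of $A$.

The derivative of the pointwise map $\omega\mapsto\Theta(\omega)$ at $\omega_T$ is
\begin{equation}\label{L}
L\beta=\|\Psi\|_{\omega_T}\,\omega_T\wedge\big(2\beta-\tfrac12(\Lambda\beta)\,\omega_T\big),
\end{equation}
which is uniformly invertible. So each $\Theta\in\mathcal K_A$ equals $\Theta(\omega)$ for a conformally balanced metric $\omega$ with $\|\omega-\omega_T\|\leq C_AT^{-1/2}$.

We recall the Bott--Chern formula. For metrics $h$ and $he^u$ on a holomorphic bundle,
\begin{equation}\label{BC}
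\tr F_{he^u}^2-\tr F_h^2=\ddb\, r(he^u,h),\qquad r(he^u,h)=2i\int_0^1\tr\big(uF_{he^{xu}}\big)\,dx .
\end{equation}

\begin{proposition}\label{inst}
Let $\Theta=\Theta(\omega)\in\mathcal K_A$, and let $E$ be $T^{1,0}X_T$ or a summand $V_a$. Then $E$ has a metric $h$ with $F_h\wedge\omega^2=0$, unique up to a constant factor. We can normalize it so that $\log(\hat h^{-1}h)$ is bounded by $C_A$ in $C^{3,1/2}$. Moreover,
\begin{equation}\label{rest}
\tr F_h^2-\tr F_{\hat h}^2=\ddb r,\qquad \|r\|_{L^2}\leq C\sqrt T+C_A ,
\end{equation}
where $r\in L^2$ depends continuously on $\Theta$ in the $C^2$ topology, and $C$ does not depend on $A$.
\end{proposition}

\begin{proof}
Integrals are taken with the measure $\Theta\wedge\omega$, which is uniformly equivalent to the volume form of $\omega_T$.

Suppose first that $E$ is of type (b). The form $F_{\hat h}$ is odd under $\iota$, supported in the caps, and independent of $T$. So $\Lambda_\omega(F_{\hat h}+\db\partial u)=0$ has a unique odd solution $u$. Odd functions have zero mean on each cap and on each unit segment of the neck, so they satisfy a Poincar\'e inequality uniformly in $T$. Hence $\|u\|_{L^2}\leq C_A$. The Schauder estimates and \eqref{BC} give all the claims.

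In the remaining cases $\det E$ is trivialized. On the neck, $E$ is the pull-back of $\bigoplus_qW_q$, where there is either one summand $W$ or the two summands $TS$ and $\mathcal O$. The $W_q$ are non-isomorphic and have trivial determinants. They are stable for every $\kappa_s$, since degrees are linear in $s$. Let $\pi_q$ be the projection onto $W_q$. The difficulty is that the $\pi_q$ produce small eigenvalues on the long neck.

\smallskip
\emph{Step 1: a reference metric.}
On $Z_j$, the bundle has a Hermitian--Yang--Mills metric $h_j$ of determinant one which converges exponentially to a direct sum $n_j$ of such metrics on the $W_q$. For the tangent bundle, $h_j$ is a constant multiple of the metric $\omega_j$. For type (a) we use \cite[Theorem 1.1]{JW}: on an asymptotically cylindrical K\"ahler manifold, a bundle asymptotic to a stable bundle has a projectively Hermitian--Yang--Mills metric that converges exponentially to a translation invariant one. We then normalize the determinant.

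No non-zero trace-free Hermitian endomorphism is parallel for $h_j$. For the tangent bundle this holds because the holonomy is $\mathrm{SU}(3)$. For type (a), such an endomorphism would converge to a trace-free holomorphic endomorphism of $W$ of the same norm.

Let $n_s$ be the direct sum of the Hermitian--Yang--Mills metrics on the $W_q$, with respect to $k_s$, whose determinants are constants $e^{\ell_q(s)}$. We take $\ell_q$ affine in $s$, with the values at $s=0,1$ given by $n_0,n_1$. By the implicit function theorem $n_s$ is smooth in $s$. Let $h_T$ be $h_j$ on the caps and $n_s+\sum_j\chi_j(h_j-n_j)$ on the neck, rescaled to have determinant one. Let $F_T$ be its curvature.

For the slowly varying metric $n_{s(t)}$ we have $\tr(\pi_qF)=\db\partial\ell_q(s)$. This is $O(1/T)$, and it vanishes for $\rho\geq1$. Therefore \eqref{patch} gives $\Lambda_{\omega_T}F_T=O(1/T)$ and, on the neck,
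\begin{equation}\label{central}
|\tr(\pi_qF_T)|\leq Ce^{-\delta\rho},\qquad |\Lambda_{\omega_T}\tr(\pi_qF_T)|\leq CT^{-1}e^{-\delta\rho}.
\end{equation}
It follows that the trace-free endomorphism $K=i\Lambda_\omega F_T$ satisfies
\begin{equation}\label{K}
\|K\|_{L^2}+\sup|K|\leq C_AT^{-1/2},\qquad |\tr(\pi_qK)|\leq C_AT^{-1/2}e^{-\delta\rho}.
\end{equation}

\smallskip
\emph{Step 2: Poincar\'e inequalities.}
Let $u\in W^{1,2}$ be trace-free and $h_T$-Hermitian, so that $|Du|^2=2|\db u|^2$. By Step 1 there is a fixed $\rho_0\geq1$ such that $h_j$ has no non-zero parallel endomorphism of this kind on $\{t_j\leq\rho_0\}$. On this compact set $h_T\to h_j$ smoothly. Hence, with $B=\{\rho\leq\rho_0\}$,
\begin{equation}\label{P1}
\|u\|_{L^2(B)}\leq C\|\db u\|_{L^2}.
\end{equation}
Let $\Sigma_t=S\times S^1\times\{t\}$. Integrating $|u|$ along the $t$-lines gives
\begin{equation}\label{P2}
\|u\|_{L^2(\Sigma_t)}\leq C\|u\|_{L^2(B)}+C\sqrt{1+\rho}\;\big\|d|u|\big\|_{L^2}.
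\end{equation}
On each fibre $S$ of the neck, put
$$\Pi u=\sum_q\frac{\pi_q}{\operatorname{rk}W_q}\int_S\tr(\pi_qu)\,\mu .$$
This is a projection onto the kernel of the fibrewise operator $\db$. Together with \eqref{P1} and \eqref{P2}, this yields
\begin{equation}\label{P3}
\|u-\Pi u\|_{L^2(\mathrm{neck})}+\|e^{-\delta\rho/2}u\|_{L^2}\leq C\|\db u\|_{L^2}.
\end{equation}
Now split the integral of $\tr(uK)$ into the contributions of the caps, of $u-\Pi u$ and of $\Pi u$. By \eqref{K} and \eqref{P3},
\begin{equation}\label{source}
\Big|\int\tr(uK)\Big|\leq C_AT^{-1/2}\|\db u\|_{L^2}.
\end{equation}

\smallskip
\emph{Step 3: existence.}
Assume for now that $\Theta$ is smooth. Let $E'\subset E$ be a saturated subsheaf with $0<\operatorname{rk}E'<\operatorname{rk}E$. Let $u$ be the trace-free part of the $h_T$-orthogonal projection onto $E'$. By the Chern--Weil formula \cite{LT}, the degree of $E'$ is a positive multiple of
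$$\int\big(\tr(uK)-|\db u|^2\big).$$
Since $|u|^2\geq1/2$, inequality \eqref{P1} bounds $\|\db u\|_{L^2}$ from below. So the degree is negative by \eqref{source}, and $E$ is stable for the balanced metric $\|\Psi\|_\omega^{1/2}\omega$. By the theorem of Li and Yau \cite{LY87}, $E$ has a Hermitian--Yang--Mills metric $h=h_Te^u$, with $u$ trace-free.

\smallskip
\emph{Step 4: the uniform estimate.}
Let $\lambda_k$ be the eigenvalues of $u$, and put $u_\infty=\sup|u|$. Multiply the equation $K+i\Lambda_\omega\db(e^{-u}\partial e^u)=0$ by $u$ and integrate by parts, using $d\Theta=0$. As in \cite{Sim}, in a unitary eigenbasis we obtain
\begin{equation}\label{energy}
\mathcal D:=\int\sum_{k,l}\frac{e^{\lambda_k-\lambda_l}-1}{\lambda_k-\lambda_l}\,\big|(\db u)_{kl}\big|^2=-\int\tr(uK).
\end{equation}
The weight $(e^x-1)/x$ is at least $1/(1+|x|)$, and it equals $1$ on the diagonal. Only diagonal entries contribute to $\db|u|$. Hence
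$$\|\db u\|^2_{L^2}\leq C(1+u_\infty)\mathcal D,\qquad \big\|d|u|\big\|^2_{L^2}\leq C\mathcal D .$$
Combining this with \eqref{source} and \eqref{energy} gives
\begin{equation}\label{grad}
\|\db u\|_{L^2}\leq C_A(1+u_\infty)T^{-1/2},\qquad \big\|d|u|\big\|^2_{L^2}\leq C_A(1+u_\infty)T^{-1}.
\end{equation}

The function $\log\tr e^u$ is comparable to $|u|$ up to an additive constant, and it satisfies $\Lambda_\omega\ddb\log\tr e^u\geq-|K|$. The local maximum principle, together with \eqref{P1}, \eqref{P2} and \eqref{grad}, gives
$$u_\infty\leq C_A\Big(1+(1+u_\infty)T^{-1/2}+\sqrt{1+u_\infty}\Big).$$
Therefore $u_\infty\leq C_A$, and $\|Du\|_{L^2}\leq C_AT^{-1/2}$.

\smallskip
\emph{Step 5: higher derivatives.}
We claim that $|Du|\leq C_A$. For K\"ahler metrics this is the interior estimate of \cite{BS}, and here is an argument in our setting. If the claim fails, rescale at maximum points of $|Du|$. In the limit we get a non-constant positive Hermitian matrix function $G$ on $\C^3$, with $G$ and $G^{-1}$ bounded, such that $\sum_k\partial_{\bar k}(G^{-1}\partial_kG)=0$.

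This equation implies that the Laplacians of $G$ and of $G^{-1}$ are positive semidefinite matrices. So the averages of $G$ over large balls converge to a matrix $G_\infty\geq G$. Hence $G\to G_\infty$ in the mean, and the averages of $G^{-1}$ converge to $G_\infty^{-1}$. This gives $G_\infty^{-1}\geq G^{-1}$. Thus $G=G_\infty$, a contradiction. Linear elliptic estimates now bound $u$ in $C^{3,1/2}$.

\smallskip
\emph{Step 6: the Bott--Chern form.}
Take $r=r(h_T,\hat h)+r(h,h_T)$. The first term is bounded pointwise by $C$, so its $L^2$ norm is at most $C\sqrt T$. For the second, \eqref{BC} gives
$$|r(h,h_T)|\leq C|\tr(uF_T)|+C_A\big(|Du|+|D^2u|\big).$$
By \eqref{central} and \eqref{P3}, $\|\tr(uF_T)\|_{L^2}\leq C_AT^{-1/2}$. Integration by parts gives
$$\|D^2u\|^2_{L^2}\leq C\|Du\|_{L^2}\|D^3u\|_{L^2}\leq C_AT^{-1/2}\cdot T^{1/2}.$$
This proves \eqref{rest}.

So far we have only used that $\Theta$ is closed, and the $L^2$ and $C^2$ bounds on $\Theta-\Theta_T$. By Hodge theory for Bott--Chern cohomology, any $\Theta\in\mathcal K_A$ is a $C^2$ limit of smooth closed real $(2,2)$-forms. So existence and the estimates extend to all of $\mathcal K_A$. For uniqueness, apply \eqref{energy} to two solutions and use that $E$ is simple. Continuity in $\Theta$ follows from uniqueness and the $C^{3,1/2}$ bound.
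\end{proof}

\begin{remark}\label{chern}
Estimate \eqref{rest} and the continuity of $r$ also hold when $h$ is the metric $\omega$ itself on $T^{1,0}X_T$. Indeed, take $r=r(\omega_T,\hat h)+r(\omega,\omega_T)$ and note that $|r(\omega,\omega_T)|\leq C_A|\omega-\omega_T|$. In this case the curvature is bounded by $C_A$ in $C^{1/2}$.
\end{remark}

\section{The gluing theorem}\label{sec5}

\noindent
It remains to correct the metric without disturbing \eqref{anomaly}. Let $\mathcal Z$ be the $L^2$ closure of the smooth exact real $2$-forms on $X_T$. For $\xi\in\mathcal Z$ we have $\partial\db\xi^{1,1}=0$. The constant in the next result does not deteriorate as the neck grows.

\begin{proposition}\label{linear}
Let $\varrho$ be a real $(1,1)$-form in $L^2$ with $\ddb\varrho\in C^{1/2}$, and let $Q$ be a real $(2,2)$-form in $C^{2,1/2}$. There is a unique $\xi\in\mathcal Z$ such that $\beta=\varrho+\xi^{1,1}$ satisfies
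$$d\big(\Theta_T+L\beta+Q\big)=0.$$
The map $(\varrho,Q)\mapsto\beta$ is continuous in $L^2$, and
$$\|\beta\|\leq C\big(T^{-1/2}+\|\varrho\|_{L^2}+\|\ddb\varrho\|_{C^{1/2}}+\|Q\|\big).$$
\end{proposition}

\begin{proof}
Consider on $\mathcal Z$ the bounded bilinear form $\mathcal B(\xi,\xi')=-\int L(\xi^{1,1})\wedge\xi'$. Let $dV=\omega_T^3/6$. For a real $2$-form $\xi$ we have pointwise
$$\xi\wedge\xi\wedge\omega_T=\big((\Lambda\xi)^2+|\xi|^2-2|\xi^{1,1}|^2\big)\,dV,$$
and \eqref{L} gives
$$-L(\xi^{1,1})\wedge\xi=\|\Psi\|_{\omega_T}\big(2|\xi^{1,1}|^2-(\Lambda\xi)^2\big)\,dV.$$
By Proposition~\ref{model}(ii), it follows that
$$\mathcal B(\xi,\xi)=\int\|\Psi\|_{\omega_T}|\xi|^2\,dV-\int\xi\wedge\xi\wedge\zeta+O(1/T)\|\xi\|_{L^2}^2 .$$

Let $\xi=d\gamma$ be smooth, and put $\dot\zeta=\partial_s(k_s/v(s))$. Stokes' theorem gives
$$\int_{X_T}\xi\wedge\xi\wedge\zeta=\pm\int_0^Ts'(t)\Big(\int_{\Sigma_t}\gamma\wedge\xi\wedge\dot\zeta\Big)dt .$$
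On the closed manifold $\Sigma_t=S\times S^1$, the form $\dot\zeta$ is closed and $\xi$ is exact. So the inner integral does not change if $\gamma$ is replaced by any other primitive of $\xi|_{\Sigma_t}$. Choosing the coexact primitive bounds it by $C\|\xi\|^2_{L^2(\Sigma_t)}$. Since $|s'|\leq C/T$, we conclude that
$$\mathcal B(\xi,\xi)\geq C^{-1}\|\xi\|^2_{L^2}.$$

As $\Theta_*$ is closed, our equation is equivalent to
$$\mathcal B(\xi,\xi')=\int\big(\Theta_T-\Theta_*+L\varrho+Q\big)\wedge\xi'\qquad\text{for all }\xi'\in\mathcal Z.$$
By Proposition~\ref{model}(i), $\|\Theta_T-\Theta_*\|\leq CT^{-1/2}$. The Lax--Milgram lemma now gives existence, uniqueness, continuity and the $L^2$ part of the estimate.

For the H\"older estimate, we use that $\ddb\beta=\ddb\varrho$ and $dL\beta=-d(\Theta_T-\Theta_*+Q)$. Let $g_{k\bar l}$ be the matrix of $\omega_T$ in a holomorphic chart. Since $*L\beta=\|\Psi\|_{\omega_T}((\Lambda\beta)\omega_T-2\beta)$, the components of $dL\beta$ are, up to a non-zero factor and terms of order zero,
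$$y_p=g^{k\bar l}\big(\partial_p\beta_{k\bar l}-2\partial_k\beta_{p\bar l}\big)$$
and their conjugates. Up to a constant factor, the components of $\Lambda\ddb\beta$ are
\begin{equation}\label{elliptic}
\begin{split}
&g^{k\bar l}\big(\partial_k\partial_{\bar l}\beta_{p\bar q}+\partial_p\partial_{\bar q}\beta_{k\bar l}-\partial_p\partial_{\bar l}\beta_{k\bar q}-\partial_k\partial_{\bar q}\beta_{p\bar l}\big)\\
&\qquad=g^{k\bar l}\partial_k\partial_{\bar l}\beta_{p\bar q}+\tfrac12\big(\partial_p\overline{y_q}+\partial_{\bar q}y_p\big)+\text{terms of order at most one in }\beta .
\end{split}
\end{equation}
So $\beta$ solves an elliptic system whose principal part is the scalar Laplacian. Interior regularity and the Schauder estimates, which are uniform in our charts, complete the proof.
\end{proof}

\begin{theorem}\label{gluing}
Let $(\kappa_0,\kappa_1,V)$ be matching data. For all large $T$, and for each of the choices {\rm(C)} and {\rm(I)}, the Strominger system on $X_T$ with gauge bundle $V$ and $\alpha'=1/(2\pi T)$ has a smooth solution. Furthermore:
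\begin{enumerate}
\item[{\rm(i)}] $\|\omega-\omega_T\|\leq CT^{-1/2}$;
\item[{\rm(ii)}] the solutions satisfy \eqref{large}, so they have a large radius limit;
\item[{\rm(iii)}] in case {\rm(I)} they satisfy the heterotic equations of motion.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Theta=\Theta(\omega)\in\mathcal K_A$. Give each $V_a$ the metric of Proposition~\ref{inst}. On the tangent bundle use the metric $\omega$ in case (C), and the metric of Proposition~\ref{inst} in case (I). Let $P(\Theta)=\tr R\wedge R-\tr F\wedge F$ be the resulting form. It is $\iota$-invariant, by uniqueness of the metrics and because the curvature of a summand of type (b) is odd.

Let $r_0$ be the form in \eqref{rest} for the tangent bundle, and let $r_V$ be the sum of those for the $V_a$. With $\eta$ as in Proposition~\ref{bianchi}, let $\varrho$ be the $\iota$-invariant part of
$$T^{-1}\eta+\frac{\alpha'}4(r_0-r_V).$$
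Then
\begin{equation}\label{rho}
\ddb(\omega_T+\varrho)=\frac{\alpha'}4P(\Theta),
\end{equation}
and
$$\|\varrho\|_{L^2}\leq CT^{-1/2}+C_AT^{-1},\qquad\|\ddb\varrho\|_{C^{1/2}}\leq C_AT^{-1}.$$

Define $Q$ by $\Theta=\Theta_T+L(\omega-\omega_T)+Q$. It is a quadratic remainder without derivatives, so $\|Q\|\leq C_AT^{-1}$. Let $\beta$ be given by Proposition~\ref{linear}, and set
$$\mathcal F(\Theta)=\Theta_T+L\beta+Q .$$
This form is closed, and it is $\iota$-invariant by uniqueness. It satisfies
$$\|\mathcal F(\Theta)-\Theta_T\|\leq C_0T^{-1/2}+C_AT^{-1},$$
with $C_0$ independent of $A$. Take $A=C_0+1$. For large $T$, the map $\mathcal F$ sends $\mathcal K_A$ to itself.

The set $\mathcal K_A$ is convex, and compact in the $C^2$ topology. It is non-empty by Proposition~\ref{linear} with $\varrho=Q=0$. The map $\mathcal F$ is continuous into $L^2$, and hence into $C^2$ by compactness. By Schauder's theorem it has a fixed point. At the fixed point $\omega-\omega_T=\beta=\varrho+\xi^{1,1}$, so \eqref{rho} becomes \eqref{anomaly}. Equations \eqref{susy} and claim (i) hold by construction.

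Now substitute \eqref{anomaly} and $dL\beta=-d(\Theta_T+Q)$ into \eqref{elliptic}. We get a nonlinear second order system for $\beta\in C^{2,1/2}$. The principal part of its linearization differs from the scalar Laplacian by at most $CT^{-1/2}$; this includes the term $\alpha'\tr R\wedge R$ in case (C). Alternate the Schauder estimates for difference quotients of this system with those for the Hermitian--Yang--Mills equations. This shows that all the metrics are smooth, and bounded in every $C^k$ uniformly in $T$, in charts of a fixed size. Claim (ii) follows.

In case (I), let $h$ be the Hermitian--Yang--Mills metric on the tangent bundle. Conjugating its Chern connection by the square root of the endomorphism that relates $h$ and $\omega$ gives an $\omega$-unitary instanton $\nabla$ with the same form $\tr R\wedge R$. Claim (iii) is then Ivanov's theorem \cite{Iv}.
\end{proof}

\begin{remark}
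The torsion of the solutions is at most $CT^{-1/2}$ in $C^1$. So the solutions of type (C) satisfy \eqref{anomaly} up to an error of order $\alpha'^{3/2}$ for every connection in the family $\nabla^{\varepsilon,\rho}$ of \cite{OUV}, including the Hull connection.
\end{remark}

\section{The threefolds $X_{m,T}$}\label{sec6}

\noindent
We now exhibit matching data with $N_0\cap N_1=0$. For the facts on K3 surfaces used here, see \cite{Huy}. Let $m\geq1$ be odd. Every even lattice of signature $(1,1)$ is the Picard lattice of a projective K3 surface. So there is a K3 surface $S$ with $\operatorname{Pic}S=\Z H_0\oplus\Z w$, where
$$H_0^2=2,\qquad H_0\cdot w=6m,\qquad w^2=-6 .$$
The quadratic form is
$$\tfrac12(xH_0+yw)^2=(x+3my)^2-3(3m^2+1)y^2 .$$
Reduction modulo $3$ shows that there are no classes of square $-2$. There are no non-zero isotropic classes, since $3(3m^2+1)$ is not a square. Finally, taking $x$ odd and $y$ even,
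\begin{equation}\label{mod16}
\xi\equiv H_0\pmod 2\quad\Longrightarrow\quad\xi^2\equiv2\pmod{16}.
\end{equation}

Put $H_1=H_0+2mw$, so that $H_1^2=2$ and $H_0\cdot H_1=2+12m^2$. After a change of sign, both $H_j$ are ample. Each defines a double cover $p_j\colon S\to\PP^2$ branched along a smooth sextic, which has genus $10$. We take $\sigma_j$ to be the covering involution, so that $N_j=\R H_j$. We denote the resulting threefolds by $X_{m,T}$.

\begin{lemma}\label{W}
Let $U_j=p_j^*T\PP^2$. The bundles $\End_0U_0$ and $\End_0U_1$ are isomorphic, and they are stable for every K\"ahler class.
\end{lemma}

\begin{proof}
We have $c_1(U_j)=3H_j$ and $c_1^2-4c_2=-6$. As the pull-back of a stable bundle by a finite map, $U_j$ is $H_j$-semistable.

Suppose that $U_j$ is not stable for a K\"ahler class $\kappa$. Then there is an exact sequence
$$0\to L'\to U_j\to L''\otimes I_Z\to0,$$
with $Z$ finite, such that $\xi=c_1(L')-c_1(L'')$ satisfies $\xi\cdot\kappa\geq0$. We have $\xi\equiv H_0\pmod2$ and $\xi^2=-6+4\operatorname{length}Z$. By \eqref{mod16}, $\xi^2>0$. So $\xi$ lies in the positive cone and $\xi\cdot H_j>0$, contradicting semistability.

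The stable bundles $U_0$ and $U_1'=U_1\otimes\mathcal O(-3mw)$ have the same Chern classes. Riemann--Roch gives $\chi(U_0,U_1')=8-6=2$. By Serre duality there is a non-zero map in one of the two directions, and by stability it is an isomorphism.

The bundle $\End_0U_0$ is polystable of rank three. If it were not stable, it would have a line bundle summand $L'$ of degree zero. Then $U_0\otimes L'\cong U_0$, so $L'$ would be trivial because $\operatorname{Pic}S$ is torsion free. This is impossible since $U_0$ is simple.
\end{proof}

The map $p_j$ induces an $\iota$-invariant morphism $Y_j\to\PP^2$. By Lemma~\ref{W}, the pull-backs of $\End_0T\PP^2$ glue to a bundle $E$ of type (a) on $X_{m,T}$.

The singular fibres of $Y_j$ are $2B_j^\pm+D_j^\pm$. Here $B_j^\pm\cong\PP^2$, and the exceptional divisors $D_j^\pm$ are ruled surfaces over the sextic. The line bundle
$$M=\mathcal O\big(B_0^--B_0^++B_1^--B_1^+\big)$$
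is of type (b), and on $Y_j$ we have $c_1(M)=\frac12(D_j^+-D_j^-)$. We set
\begin{equation}\label{V}
V=E^{\oplus4}\oplus\big(M\oplus M^{-1}\big)^{\oplus2},\qquad\kappa_j=\frac{H_j}{2m^2}.
\end{equation}

\begin{proposition}\label{example}
The data \eqref{V} satisfy the matching condition \eqref{match}.
\end{proposition}

\begin{proof}
Fix $j$ and drop it from the notation. Let $H$ be the pull-back to $Y$ of the class of a line. Then $H^2(Y,\R)$ has basis $S,H,D^+,D^-$. Since $\ch_2(\End_0T\PP^2)$ is $-3$ times the class of a point,
$$\ch_2(V^j)=-12H^2+\tfrac12\big((D^+)^2+(D^-)^2\big).$$
The intersection numbers are as follows.
$$
\begin{array}{c|ccc}
 &S&H&D^\pm\\ \hline
c_2(Y)&24&18&36\\
H^2&2&0&0\\
(D^+)^2+(D^-)^2&0&-24&-72
\end{array}
$$
For the last row, $D=D^\pm$ is disjoint from the anticanonical divisor $S$, so $D|_D=K_D$. Thus $D^3=8(1-10)=-72$. Also $H|_D$ consists of six fibres of the ruling, so $D^2\cdot H=-12$.

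For the first row we use $c_2(Y)\cdot\Sigma=\chi(\Sigma)+(S-\Sigma)\cdot\Sigma^2$, valid for any smooth divisor $\Sigma$. Here $\chi(S)=24$ and $\chi(D)=-36$. The surface over a general line is the resolution of the twelve nodes of $(\Gamma\times\PP^1)/\Z_2$, with $\Gamma$ of genus two. Its Euler number is $\frac12(-4-12)+24=16$.

Consequently $c_2(Y)+\ch_2(V^j)$ pairs to $0$ with $S$ and $D^\pm$, and to $6$ with $H$. The class $(i_j)_*(\kappa_{1-j}-\kappa_j)$ also pairs to $0$ with $S$ and $D^\pm$. Its pairing with $H$ is $(H_0\cdot H_1-2)/(2m^2)=6$.
\end{proof}

Theorem~\ref{gluing} and Proposition~\ref{example} give our main result. Its part (ii) is proved in the next section.

\begin{theorem}\label{main}
Let $m\geq1$ be odd. For all large $T$, the Strominger system on $X_{m,T}$, with the rank $16$ bundle \eqref{V} and $\alpha'=1/(2\pi T)>0$, has a smooth solution with respect to the Chern connection. It also has a smooth solution with respect to an instanton $\nabla$, which satisfies the heterotic equations of motion. Moreover:
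\begin{enumerate}
\item[{\rm(i)}] both families have a large radius limit as $T\to\infty$;
\item[{\rm(ii)}] the manifolds $X_{m,T}$ are simply connected, are not homotopy equivalent to any compact K\"ahler manifold, and realize infinitely many homotopy types as $m$ varies.
\end{enumerate}
\end{theorem}

\section{Holonomy and topology of the solutions}\label{sec7}

\noindent
For fixed $m$, the diffeomorphism type of $X=X_{m,T}$ does not depend on $T$. The next proposition proves Theorem~\ref{main}(ii).

\begin{proposition}
The manifold $X$ is simply connected and has Euler number $-108$. No class in $H^2(X,\R)$ has the hard Lefschetz property. The group $H^3(X,\Z)$ contains an element of order $2m$.
\end{proposition}

\begin{proof}
The manifold $X$ is the union of two open sets diffeomorphic to $Z_0$ and $Z_1$, whose intersection retracts onto $S\times S^1$. So $X$ is simply connected by van Kampen's theorem. The sextic has Euler number $-18$, and therefore $\chi(Z_j)=\frac12\cdot36-2\cdot36=-54$.

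Moving the fibre from $z$ to $9/z$ shows that a class on $Z_j$ restricts to a $\sigma_j$-invariant class on $S$. Hence the image of $H^2(Z_j,\Z)$ in $H^2(S,\Z)$ is exactly $\Z H_j$. Since $H_0$ and $H_1$ are independent, every $x\in H^2(X,\R)$ restricts to zero on $S$, and so $x\cup[S]=0$. But $[S]\neq0$, because $c_2(X)\cdot S=24$. Thus multiplication by $x$ is never injective on $H^2(X,\R)$.

Finally, $H^2(S\times S^1,\Z)=H^2(S,\Z)$. By the Mayer--Vietoris sequence, $H^2(S,\Z)/(\Z H_0+\Z H_1)$ injects into $H^3(X,\Z)$. The class $w$ has order $2m$ in this quotient.
\end{proof}

\begin{proposition}
For large $T$, the Bismut connection of the solutions in Theorem~\ref{main} has holonomy $\mathrm{SU}(3)$, and the dilaton is not constant.
\end{proposition}

\begin{proof}
The holonomy is contained in $\mathrm{SU}(3)$ by \eqref{susy}; see \cite{Str}. On compact subsets of $Z_0$ the metrics converge in $C^2$ to $\omega_0$, which has holonomy $\mathrm{SU}(3)$. By the Ambrose--Singer theorem, finitely many parallel transports of curvature endomorphisms of $\omega_0$ span $\mathfrak{su}(3)$. They remain independent for the Bismut connections of nearby metrics.

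The dilaton is a non-zero multiple of $\log\|\Psi\|_\omega$, up to a constant. The ratio of the values of $\|\Psi\|_\omega$ on a cap and in the middle of the neck tends to $v(1/2)/v(0)=1+3m^2$.
\end{proof}

\begin{remark}\label{flux}
Let $\Sigma$ be a $2$-cycle in $S$, and consider $S^1\times\Sigma$ in the part $\rho>1$ of the neck. The flux of the model metric through it is
$$\int_{S^1\times\Sigma}i(\db-\partial)\omega_T=\frac{2\pi}T(\kappa_1-\kappa_0)\cdot\Sigma=4\pi^2\alpha'\,\frac{w\cdot\Sigma}{m}.$$
For $m=1$ this is an integer multiple of the flux quantum $4\pi^2\alpha'$. For $m>1$ it is fractional on some cycles, so we do not claim infinitely many string vacua. Flux quantization is a condition additional to the Strominger system, and we have not verified it in full.
\end{remark}

\section{Conclusions}

\noindent
The Strominger system and the heterotic equations of motion have solutions on topologically non-K\"ahler threefolds with $\alpha'>0$, arbitrarily small curvature and arbitrarily large injectivity radius in string units. In these units the K3 fibres and the circle have size of order $\sqrt T$, and the neck has length of order $T^{3/2}$. On any region of bounded size relative to the fibres, the metric is close to a K\"ahler Ricci-flat one. The failure to be K\"ahler is a global effect of a small flux acting over a long distance, and the complex structure degenerates as the radius grows.

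We used the product structure of the blocks near $S$ in order to glue the complex structures explicitly. The matching condition \eqref{match} makes sense for any degeneration into two threefolds that meet along an anticanonical K3 surface with trivial normal bundles. We expect Theorem~\ref{gluing} to hold in that generality. It would also be interesting to know whether, in every non-K\"ahler family satisfying \eqref{large}, the diameter must grow at least like $1/\alpha'$.

\begin{thebibliography}{33}

\bibitem{Str} A. Strominger, \emph{Superstrings with torsion}, Nuclear Phys. B {\bf 274} (1986), 253--284.

\bibitem{Hull} C. Hull, \emph{Compactifications of the heterotic superstring}, Phys. Lett. B {\bf 178} (1986), 357--364.

\bibitem{LY} J. Li, S.-T. Yau, \emph{The existence of supersymmetric string theory with torsion}, J. Diff. Geom. {\bf 70} (2005), 143--181.

\bibitem{FuYau} J.-X. Fu, S.-T. Yau, \emph{The theory of superstring with flux on non-K\"ahler manifolds and the complex Monge--Amp\`ere equation}, J. Diff. Geom. {\bf 78} (2008), 369--428.

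\bibitem{Iv} S. Ivanov, \emph{Heterotic supersymmetry, anomaly cancellation and equations of motion}, Phys. Lett. B {\bf 685} (2010), 190--196.

\bibitem{AG} B. Andreas, M. Garcia-Fernandez, \emph{Solutions of the Strominger system via stable bundles on Calabi--Yau threefolds}, Commun. Math. Phys. {\bf 315} (2012), 153--168.

\bibitem{CPY} T. Collins, S. Picard, S.-T. Yau, \emph{The Strominger system in the square of a K\"ahler class}, arXiv:2211.03784.

\bibitem{GF} M. Garcia-Fernandez, \emph{T-dual solutions of the Hull--Strominger system on non-K\"ahler threefolds}, J. Reine Angew. Math. {\bf 766} (2020), 137--150.

\bibitem{FGV} A. Fino, G. Grantcharov, L. Vezzoni, \emph{Solutions to the Hull--Strominger system with torus symmetry}, Commun. Math. Phys. {\bf 388} (2021), 947--967.

\bibitem{FHP} T. Fei, Z. Huang, S. Picard, \emph{A construction of infinitely many solutions to the Strominger system}, J. Diff. Geom. {\bf 117} (2021), 23--39.

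\bibitem{FIUV} M. Fern\'andez, S. Ivanov, L. Ugarte, R. Villacampa, \emph{Non-K\"ahler heterotic string compactifications with non-zero fluxes and constant dilaton}, Commun. Math. Phys. {\bf 288} (2009), 677--697.

\bibitem{FeiYau} T. Fei, S.-T. Yau, \emph{Invariant solutions to the Strominger system on complex Lie groups and their quotients}, Commun. Math. Phys. {\bf 338} (2015), 1183--1195.

\bibitem{OUV} A. Otal, L. Ugarte, R. Villacampa, \emph{Invariant solutions to the Strominger system and the heterotic equations of motion}, Nuclear Phys. B {\bf 920} (2017), 442--474.

\bibitem{OU} A. Otal, L. Ugarte, \emph{Six dimensional homogeneous spaces with holomorphically trivial canonical bundle}, arXiv:2305.02654.

\bibitem{IP} S. Ivanov, G. Papadopoulos, \emph{A no-go theorem for string warped compactifications}, Phys. Lett. B {\bf 497} (2001), 309--316.

\bibitem{AL} A. Adams, J. Lapan, \emph{Computing the spectrum of a heterotic flux vacuum}, arXiv:0908.4294.

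\bibitem{MMS} I. Melnikov, R. Minasian, S. Sethi, \emph{Heterotic fluxes and supersymmetry}, JHEP {\bf 06} (2014), 174.

\bibitem{IsPr} D. Isra\"el, Y. Proto, \emph{A worldsheet approach to $\mathcal N=1$ heterotic flux backgrounds}, arXiv:2302.01889.

\bibitem{MP} J. McOrist, S. Picard, \emph{Stringy corrections to heterotic SU(3)-geometry}, arXiv:2507.02388.

\bibitem{Kov} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. {\bf 565} (2003), 125--160.

\bibitem{KL} A. Kovalev, N.-H. Lee, \emph{K3 surfaces with non-symplectic involution and compact irreducible $G_2$-manifolds}, Math. Proc. Cambridge Philos. Soc. {\bf 151} (2011), 193--218.

\bibitem{TY} G. Tian, S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature I}, J. Amer. Math. Soc. {\bf 3} (1990), 579--609.

\bibitem{HHN} M. Haskins, H.-J. Hein, J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Diff. Geom. {\bf 101} (2015), 213--265.

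\bibitem{SE} H. S\'a Earp, \emph{$G_2$-instantons over asymptotically cylindrical manifolds}, Geom. Topol. {\bf 19} (2015), 61--111.

\bibitem{JW} A. Jacob, T. Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, Comm. Partial Differential Equations {\bf 43} (2018), 1566--1598.

\bibitem{HS} K. Hashimoto, T. Sano, \emph{Examples of non-K\"ahler Calabi--Yau 3-folds with arbitrarily large $b_2$}, Geom. Topol. {\bf 27} (2023), 131--152.

\bibitem{Lee} N.-H. Lee, \emph{An example of non-K\"ahler Calabi--Yau fourfold}, arXiv:2102.12656.

\bibitem{GRST} M. Garcia-Fernandez, R. Rubio, C. Shahbazi, C. Tipler, \emph{Canonical metrics on holomorphic Courant algebroids}, Proc. London Math. Soc. {\bf 125} (2022), 700--758.

\bibitem{LT} M. L\"ubke, A. Teleman, \emph{The Kobayashi--Hitchin correspondence}, World Scientific, 1995.

\bibitem{LY87} J. Li, S.-T. Yau, \emph{Hermitian--Yang--Mills connection on non-K\"ahler manifolds}, in Mathematical aspects of string theory, World Scientific, 1987, 560--573.

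\bibitem{Sim} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. {\bf 1} (1988), 867--918.

\bibitem{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\end{thebibliography}
\end{document}
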